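\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\sus}{\Sigma^{\infty}_{+}}
\newcommand{\uE}{\underline{E}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator*{\holim}{holim}
\DeclareMathOperator*{\colim}{colim}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{prop}[teo]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[teo]{Definition}
\newtheorem{ex}[teo]{Example}
\theoremstyle{remark}
\newtheorem{os}[teo]{Remark}
\numberwithin{equation}{section}

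\begin{document}

\title{Cohomology of arbitrary Artin groups and the Novikov conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Novikov conjecture for all Artin groups, in integral form:
the assembly maps in algebraic $K$-theory, in $L$-theory and in the
$K$-theory of the maximal $C^*$-algebra are split injective. The main
step (Theorem \ref{t:retract}) concerns the orbit space of an arbitrary
Coxeter group $W$. We show that it is a stable retract of the classifying
space of a torsion-free group, built from $W$ and from Artin groups of
finite type. The recent solution of the $K(\pi,1)$ conjecture is used
only to identify the orbit space with the classifying space of the Artin
group. We also describe the cohomology of every Artin group with
coefficients in a rational representation of $W$. For trivial
coefficients there is one summand for each conjugacy class of elements of
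order at most two, and in affine type this gives a closed formula for the
Poincar\'e polynomial.
\end{abstract}

\maketitle

\section{Introduction}

A Coxeter system $(W,S)$, with $S$ finite, determines an Artin group
$G_W$ and a manifold $Y$ with a free $W$-action, whose \emph{orbit space}
$Y/W$ has fundamental group $G_W$ (see Section \ref{s:prelim}).
Callegaro, Moroni and Salvetti \cite{CMS} computed the cohomology of the
affine groups of type $\tilde A$ by embedding them in Artin groups of
finite type. Here we compare an arbitrary Artin group with all of its
finite type pieces at once. The comparison homomorphism need not be
injective, but it loses no homology. This is enough to prove our main
result.

\begin{teo}\label{t:novikov}
For every Artin group $G=G_W$ the assembly maps
\begin{align}
K_*(BG)&\longrightarrow K_*(C^*_{\max}G),\label{e:a1}\\
H_*(BG;\mathbf K(\Z))&\longrightarrow K_*(\Z G),\label{e:a2}\\
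H_*(BG;\mathbf L(\Z))&\longrightarrow L^{\langle-\infty\rangle}_*(\Z G)
\label{e:a3}
\end{align}
are split injective. In particular, every Artin group satisfies the
Novikov conjecture on the homotopy invariance of higher signatures.
\end{teo}

The comparison is the following statement. We write $\sus X$ for the
suspension spectrum of a space $X$ with a disjoint base point added.

\begin{teo}\label{t:retract}
For every Coxeter system $(W,S)$ there are an extension
$$1\to N\to\Gamma\to W\to 1$$
and a map $f\colon Y/W\to B\Gamma$ such that:
\begin{enumerate}
\item $\Gamma$ is countable and torsion-free;
\item every finitely generated subgroup of $N$ embeds in an Artin group
of finite type;
\item $\sus f$ has a left homotopy inverse, so that $f$ is split
injective in every generalized homology theory.
\end{enumerate}
\end{teo}

The proof uses a homotopy limit over the finite parabolic subgroups of
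$W$, subject to a finiteness condition on supports. Formed in spectra,
this limit gives back $\sus Y$. Formed in spaces, it gives a classifying
space for $N$.

The same decomposition of the homology of $Y$ leads to a formula for the
rational cohomology. For $J\subset S$, let $N_J$ be the group of elements
of $W$ which permute the simple roots indexed by $J$, and let
$\varepsilon_J\colon N_J\to\{\pm1\}$ be the sign of this permutation.
Consider the subsets $J$, including $\emptyset$, such that $W_J$ is
finite and its longest element acts as $-1$ on the span of its roots. Let
$\mathcal J$ contain one such $J$ for each conjugacy class of these
subgroups $W_J$. By \cite{Ri}, $\mathcal J$ indexes the conjugacy classes
of elements of order at most two in $W$.

\begin{teo}\label{t:rational}
For every Artin group $G_W$,
$$H^k(G_W;\Q)\ \cong\ \bigoplus_{J\in\mathcal J}
H^{k-|J|}(N_J;\Q_{\varepsilon_J}).$$
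\end{teo}

Theorem \ref{t:twisted} gives the version with coefficients in any
$\Q W$-module, and Corollary \ref{c:affine} the resulting formula in
affine type.

Theorems \ref{t:novikov} and \ref{t:rational} use the fact that $Y/W$ is
aspherical. This was proved in \cite{De} for finite type, in \cite{CD}
for type FC and in dimension two, and in \cite{PS} for affine type. The
general case is the main theorem of the recent preprint \cite{OAI}.
Theorems \ref{t:retract} and \ref{t:twisted} do not depend on that
preprint, and neither do Theorems \ref{t:novikov} and \ref{t:rational}
for the families just listed.

The Novikov conjecture, or a stronger statement, was known for several
classes of Artin groups. For finite type it follows from linearity
\cite{CW,Di} and \cite{GHW}. For type FC see \cite{GN,HO2}, for large
type \cite{HO1}, and for the affine types $\tilde A,\tilde B,\tilde C$
\cite{Rou}. These proofs rest on linearity, on non-positive curvature or
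on fibrations, and we use no such property of $G_W$ itself. We know of no
earlier proof for the affine types
$\tilde E_6,\tilde E_7,\tilde E_8,\tilde F_4$. The rational cohomology of
Artin groups of finite type was computed by Brieskorn \cite{Br}. Its
description by involutions is due to Felder and Veselov \cite{FV}, and
Theorem \ref{t:rational} extends their result to infinite $W$. For
computations in affine type see \cite{CMS,Pa} and, with integer
coefficients, \cite{We}.

Some of our tools have a history. Proving the Novikov conjecture by
pulling classes back from a better understood group is a classical
strategy; compare \cite{CGM}. Diagrams of spaces over an intersection
poset were used in \cite{ZZ}. Maps from an arrangement group to products
of groups of subarrangements were studied in \cite{CFR}, and retractions
of Salvetti complexes onto parabolic subcomplexes in \cite{GP}.

\section{Preliminary results}\label{s:prelim}

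\subsection{Coxeter groups and orbit spaces}
For the facts in this subsection see \cite{Bo,Vi}. Let $V$ be the dual of
the standard geometric representation of $W$, so that $W$ is a discrete
subgroup of $GL(V)$. Let $R$ be the set of reflections of $W$. Each
$r\in R$ has two roots $\pm\alpha_r\in V^*$ and fixes the hyperplane
$H_r=\ker\alpha_r$. The interior $U$ of the Tits cone is open and convex,
and the family $\{H_r\}$ is locally finite in $U$. A \emph{chamber} is a
component of $U\setminus\bigcup_r H_r$.

Let $\cP$ be the poset of \emph{finite parabolic subgroups}, that is, of
conjugates of finite subgroups $W_J$ with $J\subset S$. The trivial group
is included. These are exactly the stabilizers of the points of $U$, and
every finite subgroup of $W$ lies in one of them. The map $Q\mapsto V^Q$
is an order-reversing bijection from $\cP$ onto the set of intersections
of hyperplanes $H_r$ which meet $U$. A reflection $r$ lies in $Q$ if and
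only if $H_r\supset V^Q$. We put $\rk Q=\operatorname{codim}V^Q$ and
denote by $d$ the largest of these ranks.

Set
$$Y=(U+iV)\setminus\bigcup_{r\in R}(H_r)_\C,\qquad
Y_Q=V_\C\setminus\bigcup_{r\in R\cap Q}(H_r)_\C\quad(Q\in\cP).$$
Thus $Y\subset Y_Q\subset Y_T$ whenever $T\le Q$. The group $W$ acts
freely and properly on $Y$, and $\pi_1(Y/W)=G_W$ \cite{Le}. The space
$Y/W$ is homotopy equivalent to the finite Salvetti complex \cite{Sa};
see also \cite[Section 5]{CMS}.

Up to a linear factor, $Y_Q$ is the complement of the reflection
arrangement of the finite Coxeter group $Q$. By Deligne's theorem
\cite{De}, $Y_Q/Q$ is an aspherical manifold. Its fundamental group is an
Artin group of finite type, which is therefore torsion-free. The general
result is the following.

\begin{teo}[\cite{OAI}]\label{t:kpi1}
For every Coxeter system with $S$ finite, the Salvetti complex is
aspherical. Equivalently, $Y/W$ is a model for $BG_W$.
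\end{teo}

\subsection{Stars}
Let $Q\in\cP$. The hyperplanes of the reflections of $Q$ cut $V$ into
facets, and we call the open ones \emph{$Q$-chambers}. For a facet $F$,
let $O$ be the set of points lying strictly on the same side as $F$ of
each of these hyperplanes that does not contain $F$. We call such a set
$O$ a \emph{$Q$-star}. It is open and convex, hence equal to the interior
of its closure. Its \emph{type} $\tau(O)\in\cP$ is the stabilizer of $F$
in $Q$. Equivalently, $\tau(O)$ is generated by the reflections of $Q$
whose hyperplanes meet $O$. Put
$$Y_Q(O)=Y_Q\cap(O+iV).$$

\begin{lem}\label{l:star}
Let $O$ be a $Q$-star.
\begin{enumerate}
\item[(a)] The $Q$-chambers contained in $O$ form one $\tau(O)$-orbit,
and their union is dense in $O$.
\item[(b)] For $T\in\cP$ with $T\le Q$, the subspace $V^T$ meets $O$ if
and only if $T\le\tau(O)$.
\item[(c)] The inclusion $Y_Q(O)\subset Y_{\tau(O)}$ is a homotopy
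equivalence.
\end{enumerate}
\end{lem}

\begin{proof}
(a) These are the $Q$-chambers whose closure contains $F$, and the
stabilizer of $F$ permutes them transitively.

(b) If $T\le\tau(O)$, then $F\subset V^T\cap O$. If $V^T$ meets $O$, then
so does the hyperplane of every reflection of $T$.

(c) We have $Y_Q(O)=Y_{\tau(O)}\cap(O+iV)$. The homotheties with centre
at a fixed point of $F$ and ratio in $(0,1]$ preserve both spaces. For
small ratio they carry any given compact subset of $Y_{\tau(O)}$ into
$Y_Q(O)$. So the inclusion is a weak equivalence of manifolds.
\end{proof}

\begin{lem}\label{l:hull}
Let $E$ be a finite non-empty set of chambers. Let $R(E)$ be the finite
set of reflections whose hyperplanes separate two members of $E$. For
every $Q\in\cP$ there is a $Q$-star which contains all members of $E$ and
whose type is generated by $Q\cap R(E)$.
\end{lem}

\begin{proof}
Fix $C_0\in E$ and let $D_0$ be the $Q$-chamber containing it. The
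reflections in the walls of $D_0$ are Coxeter generators of $Q$. Each
$C\in E$ lies in a $Q$-chamber $w_CD_0$ with $w_C\in Q$. If
$w_C=s_1\cdots s_l$ is a reduced word, the reflections of $Q$ separating
$C_0$ from $C$ are
$$s_1\cdots s_{j-1}s_js_{j-1}\cdots s_1\qquad(1\le j\le l).$$
They generate $\langle s_1,\dots,s_l\rangle$. A hyperplane which
separates two members of $E$ separates one of them from $C_0$. Hence
$Q\cap R(E)$ generates $\langle I\rangle$, where $I$ is the set of all
letters of the words $w_C$. The star of the face of $D_0$ with stabilizer
$\langle I\rangle$ contains every $w_CD_0$.
\end{proof}

\subsection{Brieskorn's lemma over a convex set}
Let $\cB$ be a finite set of linear hyperplanes in $V$, and let $M(\cB)$
be the complement of their complexifications in $V_\C$. For an
intersection $X$ of members of $\cB$, let $\cB_X$ be the set of members
containing $X$. We recall the following from \cite{Br}; see also
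\cite[Chapter 5]{OT}. The ring $H^*(M(\cB);\Z)$ is free abelian of finite
rank and vanishes above the rank of $\cB$. It is generated by the degree
one classes of the defining linear forms. Finally, \emph{Brieskorn's
lemma} says that restriction gives an isomorphism
$$\bigoplus_{\operatorname{codim}X=k}H^k(M(\cB_X))\ \cong\ H^k(M(\cB)).$$
From now on (co)homology has integer coefficients unless others are
shown.

\begin{lem}\label{l:convex}
Let $O\subset V$ be non-empty, open and convex. The inclusions induce an
isomorphism
$$H_k\big(M(\cB)\cap(O+iV)\big)\ \cong\
\bigoplus_{\operatorname{codim}X=k,\ X\cap O\ne\emptyset}H_k(M(\cB_X)).$$
If $X$ has codimension $k$ and misses $O$, the map to $H_k(M(\cB_X))$ is
zero.
\end{lem}

\begin{proof}
Let $j$ be the inclusion of $M(\cB)\cap\Omega$ in $\Omega=O+iV$. The
stalk of $R^kj_*\Z$ at $z$ is $H^k(M(\cB_z))$, where $\cB_z$ is the set
of hyperplanes whose complexification contains $z$. Let $X$ have
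codimension $k$. A class in $H^k(M(\cB_X))$ defines a global section of
$R^kj_*\Z$. This section vanishes at any $z\notin X_\C$, since there
$\cB_X\cap\cB_z$ has rank less than $k$.

By Brieskorn's lemma on stalks, these sections identify $R^kj_*\Z$ with
the direct sum, over $X$, of the constant sheaves with fibre
$H^k(M(\cB_X))$ on the closed sets $X_\C\cap\Omega$. Each of these sets
is convex, and is non-empty exactly when $X$ meets $O$. The Leray
spectral sequence of $j$ is therefore concentrated in one column. This
proves the isomorphism in cohomology. All the groups are free of finite
rank, so it dualizes.

For the last assertion, the map factors through
$H_k(M(\cB_X)\cap\Omega)$. This group is zero by the first assertion
applied to $\cB_X$.
\end{proof}

For $T\in\cP$ put $L_T=H_{\rk T}(Y_T)$.

\begin{cor}\label{c:homology}
The inclusions into the spaces $Y_T$ induce isomorphisms
\begin{align}
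H_k(Y_Q(O))&\cong\bigoplus_{T\le\tau(O),\ \rk T=k}L_T
&&\text{for every $Q$-star $O$,}\label{e:local}\\
H_k(Y)&\cong\bigoplus_{T\in\cP,\ \rk T=k}L_T.\label{e:global}
\end{align}
If $T\le Q$ has rank $k$ and $T\not\le\tau(O)$, the map
$H_k(Y_Q(O))\to L_T$ is zero.
\end{cor}

\begin{proof}
For stars, combine Lemmas \ref{l:convex} and \ref{l:star}(b). For $Y$,
exhaust $U$ by open convex sets $O$ with compact closure in $U$. Apply
Lemma \ref{l:convex} to the finite set of hyperplanes $H_r$ meeting $O$,
and pass to the direct limit.
\end{proof}

\section{The homology of the orbit space}\label{s:main}

\subsection{Proof of Theorem \ref{t:retract}}
The homotopy limit of the spectra $\sus Y_Q$ has homology $\prod_T L_T$,
whereas \eqref{e:global} is a direct sum. The following definition
imposes the missing finiteness of supports in a $W$-equivariant way.

\begin{df}
A \emph{frame} is a family $O=(O_Q)_{Q\in\cP}$, where $O_Q$ is a
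$Q$-star, such that:
\begin{enumerate}
\item[(F1)] $O_Q\subset O_T$ whenever $T\le Q$;
\item[(F2)] the set of types $\{\tau(O_Q)\mid Q\in\cP\}$ is finite;
\item[(F3)] some chamber is contained in every $O_Q$.
\end{enumerate}
A frame \emph{contains} a subset of $V$ if every $O_Q$ does. The set
$\cF$ of frames is ordered by inclusion in each component. The group $W$
acts on it by $(wO)_{wQw^{-1}}=wO_Q$.
\end{df}

\begin{lem}\label{l:frames}
The poset $\cF$ is directed and has a countable cofinal subset. Every
compact subset of $U$ is contained in a frame.
\end{lem}

\begin{proof}
Let $T\le Q$, let $O$ be a $Q$-star containing a chamber $C$, and let
$O'$ be a $T$-star. We claim that
\begin{equation}\label{e:incl}
gC\subset O'\ \text{ for all }g\in\tau(O)\quad\Longrightarrow\quad
O\subset O'.
\end{equation}
Indeed, $O'$ contains every $Q$-chamber that it meets. By Lemma
\ref{l:star}(a) it then contains a dense subset of $O$. Hence $O$ lies in
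the interior of the closure of $O'$, which is $O'$.

Now let $E$ be a finite set of chambers and $C\in E$. We construct a
frame $O^E$ containing all members of $E$, by descending induction on the
rank. Put $E_d=E$. Given the finite set $E_j$, let $O^E_Q$, for each $Q$
of rank $j$, be the star obtained from $E_j$ by Lemma \ref{l:hull}. The
types of these stars are generated by subsets of the finite set $R(E_j)$,
so there are finitely many of them. Each is a finite group. Hence
$$E_{j-1}=E_j\cup\{gC\mid g\in\tau(O^E_Q),\ \rk Q=j\}$$
is finite, and the induction continues. Conditions (F2) and (F3) hold by
construction. If $T<Q$, then $\rk T<\rk Q$, so (F1) follows from
\eqref{e:incl}.

If $O$ is any frame and $C$ is a chamber contained in it, the set
$E(O)=\{gC\mid g\in\tau(O_Q),\ Q\in\cP\}$ is finite by (F2). By
\eqref{e:incl} with $T=Q$, we have $O\le O^E$ whenever $E\supset E(O)$.
So any two frames have an upper bound, and the countably many frames
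$O^E$ are cofinal.

Finally, let $K\subset U$ be compact and non-empty, and let $E$ be the
finite set of chambers whose closure meets $K$. Then $K$ lies in the
interior of the union of these closures, hence in every $O^E_Q$.
\end{proof}

By (F1), a frame $O$ defines a diagram $Q\mapsto Y_Q(O_Q)$ on
$\cP^{\mathrm{op}}$, whose maps are inclusions. Put
\begin{gather*}
Y(O)=Y\cap\bigcap_Q Y_Q(O_Q),\\
\bN(O)=\holim_Q Y_Q(O_Q),\qquad \bZ(O)=\holim_Q\sus Y_Q(O_Q).
\end{gather*}
We use the formulas of \cite{BK} for homotopy limits and colimits, and a
functorial $\Omega$-spectrum model for $\sus$. There are canonical maps
$Y(O)\to\bN(O)$ and $\sus\bN(O)\to\bZ(O)$, natural in $O$ and compatible
with the action of $W$. Let $Y'$, $\bN$ and $\bZ$ be the homotopy
colimits over $\cF$ of $Y(O)$, $\bN(O)$ and $\bZ(O)$. We obtain
$W$-equivariant maps
$$Y\longleftarrow Y'\longrightarrow\bN,\qquad\sus\bN\longrightarrow\bZ.$$
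By Lemma \ref{l:frames}, $\cF$ is directed and every compact subset of
$Y$ lies in some $Y(O)$. So $Y'\to Y$ is a weak equivalence.

Two more lemmas are needed.

\begin{lem}\label{l:stable}
The composite $\sus Y'\to\sus\bN\to\bZ$ is a weak equivalence.
\end{lem}

\begin{proof}
The nerve of $\cP$ has dimension $d$. Hence $\bZ(O)$ is the top of a
finite tower with layers
$$\prod_{Q_0>\dots>Q_s}\Sigma^{-s}\sus Y_{Q_s}(O_{Q_s})
\qquad(0\le s\le d).$$
In particular $\bZ(O)$ and $\bZ$ have no homotopy below degree $-d$. So
it suffices to show that the composite is an isomorphism in homology.

Integral homology commutes with products of uniformly bounded below
spectra, because $H\Z$ has finite skeleta \cite[Part III, 15.2]{Ad}. The
tower therefore gives a spectral sequence with finitely many columns,
natural in $O$, which converges to $H_*(\bZ(O))$. Passing to the direct
limit over $\cF$, we get a convergent spectral sequence
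\begin{equation}\label{e:ss}
E_2^{s,k}=\colim_{O}\ {\lim_Q}^s\,H_k(Y_Q(O_Q))\ \Longrightarrow\
H_{k-s}(\bZ).
\end{equation}

For $T\in\cP$ of rank $k$, let $D_T^O(Q)$ be $L_T$ if $T\le\tau(O_Q)$,
and zero otherwise. By Corollary \ref{c:homology},
$$H_k(Y_Q(O_Q))=\bigoplus_{\rk T=k}D_T^O(Q).$$
The $T$-th coordinate is induced by the inclusion into $Y_T$. So the maps
obtained by decreasing $Q$, or by increasing $O$, respect this
decomposition, and they are the identity between any two non-zero copies
of $L_T$. By (F2), for a fixed frame $O$ only finitely many of the
diagrams $D_T^O$ are non-zero. Thus $\lim^s$ commutes with the sum, and
$$E_2^{s,k}=\bigoplus_{\rk T=k}\ \colim_O\ {\lim}^s D_T^O .$$

Fix $T$ and a point $x\in V^T\cap U$. The frames containing $x$ are
cofinal. For such a frame, Lemma \ref{l:star}(b) shows that $D^O_T(Q)$ is
$L_T$ exactly when $Q\ge T$. The complex
$\prod_{Q_0>\dots>Q_s}D_T^O(Q_s)$ computing $\lim^*D^O_T$ is then the
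cochain complex, with coefficients in $L_T$, of the nerve of
$\{Q\in\cP\mid Q\ge T\}$. This nerve is a cone. Hence $\lim^0D_T^O=L_T$
and the higher limits vanish.

So \eqref{e:ss} collapses, and the projections $\bZ\to\sus Y_T$ induce an
isomorphism $H_k(\bZ)\cong\bigoplus_{\rk T=k}L_T$. The composite of
$H_k(Y')\to H_k(\bZ)$ with it is the isomorphism \eqref{e:global}.
\end{proof}

Since $Y$ is connected, the image of $Y'$ lies in a single path component
$\bN^0$ of $\bN$, and this component is $W$-invariant.

\begin{lem}\label{l:group}
The space $\bN^0$ is aspherical. The group $N=\pi_1(\bN^0)$ is countable,
and each of its finitely generated subgroups embeds in an Artin group of
finite type.
\end{lem}

\begin{proof}
Choose a base point in a chamber, and consider only the cofinal set of
frames $O$ containing it. Each $Y_Q(O_Q)$ is aspherical, by Lemma
\ref{l:star}(c) and Deligne's theorem. Its loop space is thus naturally
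weakly equivalent to the discrete group $\pi_1Y_Q(O_Q)$. Loop spaces
commute with homotopy limits, and the homotopy limit of a diagram of sets
is its limit. So the base component of $\bN(O)$ is aspherical, with
fundamental group
$$N_O=\lim_Q\pi_1Y_Q(O_Q).$$

Let $(g_Q)\in N_O$, fix $Q$, and put $T=\tau(O_Q)$. The composite
$Y_Q(O_Q)\subset Y_T(O_T)\subset Y_T$ is a homotopy equivalence. Hence
$g_Q$ is determined by the image of $g_T$ in $\pi_1Y_T$. It follows that
$$N_O\longrightarrow\prod_{T\text{ a type of }O}\pi_1Y_T$$
is injective. The product is finite by (F2), so it is a subgroup of an
Artin group of finite type. For $O\le O'$ this injection factors through
$N_{O'}$, so $N_O\to N_{O'}$ is injective too.

Homotopy groups commute with directed homotopy colimits. Therefore
$\bN^0$ is aspherical and $N$ is the directed union of the groups $N_O$.
It is countable by Lemma \ref{l:frames}.
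\end{proof}

\begin{proof}[Proof of Theorem \ref{t:retract}]
Write $X_{hW}$ for the homotopy orbits of a $W$-space or $W$-spectrum
$X$, and put $\Gamma=\pi_1(\bN^0_{hW})$. By Lemma \ref{l:group},
$\bN^0_{hW}$ is weakly equivalent to $B\Gamma$, the group $\Gamma$ is a
countable extension of $W$ by $N$, and (2) holds.

Since $W$ acts freely and properly on $Y$, the map $Y'_{hW}\to Y/W$ is a
weak equivalence. Let $f$ correspond to $Y'_{hW}\to\bN^0_{hW}$. Homotopy
orbits commute with $\sus$ and preserve weak equivalences. So by Lemma
\ref{l:stable} the composite
$$\sus(Y/W)\xrightarrow{\ \sus f\ }\sus B\Gamma\longrightarrow\bZ_{hW}$$
is a weak equivalence. This proves (3).

It remains to show that $\Gamma$ is torsion-free. Let $\gamma\in\Gamma$
have finite order. Its image $w\in W$ lies in some $Q\in\cP$. The
projections $\bN(O)\to Y_Q(O_Q)\subset Y_Q$ define a $Q$-equivariant map
$\bN^0\to Y_Q$. This induces a homomorphism from the preimage of $Q$ in
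$\Gamma$ to $\pi_1(Y_Q/Q)$, compatible with the projections of both
groups onto $Q$. Since $\pi_1(Y_Q/Q)$ is torsion-free, $\gamma$ maps to
the identity, and so $w=1$. Hence $\gamma\in N$, and $N$ is torsion-free
by (2).
\end{proof}

\subsection{Other computations}
Over $\Q$, the decomposition \eqref{e:global} can be realized
equivariantly on the level of chains. We write $N_W(Q)$ for the
normalizer of $Q$; it acts on $L_Q$.

\begin{teo}\label{t:twisted}
For every $\Q W$-module $M$,
$$H^k(Y/W;M)\ \cong\ \bigoplus_Q H^{k-\rk Q}\big(N_W(Q);\Hom(L_Q,M)\big),$$
where $Q$ runs over representatives of the conjugacy classes in $\cP$.
\end{teo}

\begin{proof}
Define $\varphi\colon\C^*\to S^1$ by
$$\varphi(a+ib)=u^2/|u|^2,\qquad u=a+ib\max(0,1-|a|).$$
This map is even, has degree two, and equals $1$ where $|a|\ge1$. For
$r\in R$ put $\varphi_r=\varphi\circ\alpha_r$. It does not depend on the
sign of the root.

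Let $K\subset U$ be compact. We claim that $|\alpha_r|\ge1$ on $K$ for
all but finitely many $r$. A reflection is a continuous function of its
root and $W$ is discrete, so only finitely many roots lie in any bounded
set. If the claim failed, there would be hyperplanes $H_r$ accumulating
at a point of $K$, contrary to local finiteness.

So the $\varphi_r$ define a continuous map $\Phi\colon Y\to\T$, where
$\T$ is the union of the tori $(S^1)^{R_0}$ over the finite subsets
$R_0\subset R$, with its product cell structure. The map $\Phi$ is
equivariant, with $W$ permuting the coordinates of $\T$. The skeleta of
$\T$ are invariant and its cellular differential is zero. Hence, in the
derived category of $\Q W$-modules,
$$C_*(\T;\Q)\ \simeq\ \bigoplus_k\Lambda^k(\Q^{(R)})[k],$$
where $\Q^{(R)}$ is the vector space with basis $R$.

For $Q\in\cP$ of rank $k$, let $\Lambda_Q$ be spanned by the products
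$r_1\wedge\dots\wedge r_k$ with $H_{r_1}\cap\dots\cap H_{r_k}=V^Q$. The
coordinate projection
$\Lambda^k(\Q^{(R)})\to\bigoplus_{\rk Q=k}\Lambda_Q$ is equivariant. The
resulting map $H_k(Y;\Q)\to\Lambda_Q$ is given by evaluating products of
the classes $\varphi_r^*[S^1]$ with $r\in Q$. These products are defined
on $Y_Q$ and span $H^k(Y_Q;\Q)$. So the map factors through an injection
$\iota_Q\colon L_Q\otimes\Q\to\Lambda_Q$.

The group $N_W(Q)$ acts on $\Lambda_Q$ through a finite quotient, so
$\iota_Q$ has an $N_W(Q)$-equivariant left inverse. Choose one for each
conjugacy class and transport it by $W$. Composing all these maps gives a
morphism
$$C_*(Y;\Q)\longrightarrow C_*(\T;\Q)\longrightarrow
\bigoplus_{Q\in\cP}(L_Q\otimes\Q)[\rk Q]$$
in the derived category. It induces \eqref{e:global} in homology, so it
is an isomorphism. The action on $Y$ is free and proper, hence
$H^*(Y/W;M)=\operatorname{Ext}^*_{\Q W}(C_*(Y;\Q),M)$. The summands
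indexed by the conjugates of $Q$ form a module induced from $N_W(Q)$, and
Shapiro's lemma gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:rational}]
By Theorem \ref{t:kpi1} we may apply Theorem \ref{t:twisted} with $M=\Q$.
Let $Q=W_J$. Since $Q$ acts simply transitively on its chambers,
$N_W(Q)=Q\rtimes N_J$. As $Q$ is finite, the corresponding summand is the
cohomology of $N_J$ with coefficients in
$$\Hom(L_Q,\Q)^Q=H^{|J|}(Y_Q/Q;\Q).$$
By Brieskorn's computation \cite{Br} (see also \cite{FV}) and the
K\"unneth formula, this space has dimension one if $Q$ contains $-1$, and
is zero otherwise.

In the first case it is generated by the dual of the unique top cell of
the Salvetti complex of $Q$. This cell is the convex hull of a regular
orbit in $V/V^Q$. The group $N_J$ acts on $V/V^Q$ by permuting the
coordinates $\alpha_s$, $s\in J$. If we take the orbit of the point with
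all coordinates equal to $1$, then $N_J$ preserves the cell and acts on
its orientation by $\varepsilon_J$.
\end{proof}

Suppose now that $W$ is irreducible affine, acting on Euclidean space.
Let $E_J$ be the direction of the affine subspace fixed by $W_J$, and let
$\overline N_J$ be the finite group of linear parts of the elements of
$N_J$. The kernel of $N_J\to\overline N_J$ is a lattice of translations
in $E_J$, on which $\varepsilon_J$ is trivial. So the real cohomology of
$N_J$ twisted by $\varepsilon_J$ is
$(\Lambda^*E_J^*\otimes\varepsilon_J)^{\overline N_J}$, and we obtain:

\begin{cor}\label{c:affine}
The Poincar\'e polynomial of an irreducible affine Artin group is
$$\sum_{J\in\mathcal J}\ \frac{t^{|J|}}{|\overline N_J|}
\sum_{g\in\overline N_J}\varepsilon_J(g)\det(1+tg\mid E_J).$$
\end{cor}

\begin{ex}
In type $\tilde A_{n-1}$, $n\ge3$, the subgroups $W_J$ with
$J\in\mathcal J$ have type $A_1^j$. Put $m=n-2j$. There is one class if
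$m>0$, and there are two if $m=0$. The group $\overline N_J$ is
$S_j\times S_m$, the character $\varepsilon_J$ is the sign of $S_j$, and
$E_J\oplus\R\cong\R^j\oplus\R^m$. A class contributes $1$ if $j=0$,
$t^{2j-1}+t^{2j}$ if $j,m>0$, and $t^{n-1}$ if $m=0$. The total is
$1+t+\dots+t^{n-1}$, with one further term $t^{n-1}$ when $n$ is even.
This agrees with \cite[Theorem 3.3 and Section 4.1]{CMS}.
\end{ex}

\section{More consequences}\label{s:assembly}

Let $\Gamma$ be the group of Theorem \ref{t:retract} and
$\pi\colon\Gamma\to W$ its projection. We first show that the three
assembly maps are split injective for $\Gamma$, and then descend to
$G_W$.

\subsection{The $C^*$-algebraic assembly map}
We use the following facts about countable groups. Linear groups are
exact \cite{GHW}. Exactness is preserved by extensions and increasing
unions \cite{KW}. An exact group acts amenably on a compact space
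\cite{Oz}. For a group with such an action, the Baum--Connes assembly map
is split injective \cite{Hi}.

\begin{prop}\label{p:cstar}
The group $\Gamma$ is exact, and \eqref{e:a1} is split injective for
$\Gamma$.
\end{prop}

\begin{proof}
Artin groups of finite type are linear \cite{CW,Di}. So $N$ is an
increasing union of linear groups, and is exact. The group $W$ is linear,
hence $\Gamma$ is exact. Since $\Gamma$ is torsion-free, its
Baum--Connes map is the composite
$$K_*(B\Gamma)\to K_*(C^*_{\max}\Gamma)\to K_*(C^*_r\Gamma).$$
The composite is split injective, and therefore so is the first map.
\end{proof}

\subsection{The algebraic assembly maps}
We write $H^G_*(-;\mathbf K)$ and $H^G_*(-;\mathbf L)$ for the
equivariant homology theories of \cite{LR}, with $L$-theory decoration
$\langle-\infty\rangle$. With coefficients in $\Z$, the maps \eqref{e:a2}
and \eqref{e:a3} are induced by $EG\to\mathrm{pt}$. We write $\uE G$ for
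the classifying space for proper actions. Three known results are needed.

\begin{enumerate}
\item[(A)] Let $\mathcal{FJ}$ be the class of groups satisfying the
Farrell--Jones conjecture in $K$- and $L$-theory, with coefficients in
additive categories and with finite wreath products. It is closed under
subgroups, overgroups of finite index and directed unions \cite{Lu}. It
contains the Artin groups of finite type \cite{HO2,CCGHO}. For a
torsion-free $\Delta\in\mathcal{FJ}$, the maps \eqref{e:a2} and
\eqref{e:a3} are isomorphisms, and $K_i(\Z\Delta)=0$ for $i<0$ \cite{LR}.

\item[(B)] Given $\pi\colon\Gamma\to W$, there is an additive
$W$-category with involution $\cC$ such that
$H^\Gamma_*(\pi^*X;\mathbf K_\Z)\cong H^W_*(X;\mathbf K_\cC)$, naturally
in the $W$-CW-complex $X$, and likewise for $\mathbf L$ \cite{BR,BL}.

\item[(C)] Let $G$ be a finitely generated linear group in characteristic
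zero with a finite-dimensional model for $\uE G$, and let $\cC$ be an
additive $G$-category. Then
$H_*^G(\uE G;\mathbf K_\cC)\to H_*^G(\mathrm{pt};\mathbf K_\cC)$ is split
injective. The same holds for $\mathbf L$ if $\cC$ has an involution and,
for each finite $F\le G$, the groups $H_i^G(G/F;\mathbf K_\cC)$ vanish
for $i\ll0$. See \cite{Ka}, which extends \cite{BRo}.
\end{enumerate}

\begin{prop}\label{p:algebraic}
The maps \eqref{e:a2} and \eqref{e:a3} are split injective for $\Gamma$.
\end{prop}

\begin{proof}
Let $F\le W$ be finite and $\Delta=\pi^{-1}(F)$. By Theorem
\ref{t:retract}(2) and (A), we have $N\in\mathcal{FJ}$, hence
$\Delta\in\mathcal{FJ}$. As $\Delta$ is torsion-free, its two assembly
maps are isomorphisms and its negative $K$-groups vanish.

Let $X$ be the Davis complex of $W$, a finite-dimensional model for
$\uE W$. In either theory, the assembly map of $\Gamma$ factors as
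$$H_*^\Gamma(E\Gamma\times\pi^*X)\longrightarrow H_*^\Gamma(\pi^*X)
\longrightarrow H_*^\Gamma(\mathrm{pt}).$$
The orbits of $\pi^*X$ have the form $\Gamma/\Delta$ with $\Delta$ as
above. For such an orbit in place of $\pi^*X$, the first map is the
assembly map of $\Delta$. By induction over the skeleta of $X$, the first
map is therefore an isomorphism.

By (B), the second map is the map considered in (C), for $G=W$. The group
$W$ is finitely generated and linear over $\R$, and
$$H_i^W(W/F;\mathbf K_\cC)\cong K_i(\Z\Delta)=0\qquad(i<0).$$
So the second map is split injective in both theories.
\end{proof}

\subsection{Proof of Theorem \ref{t:novikov}}
By Theorem \ref{t:kpi1}, the map $f$ is a map $BG_W\to B\Gamma$, and so
is induced by a homomorphism $G_W\to\Gamma$. Consider any one of the
three assembly maps and write it as $\mu_G\colon h_*(BG)\to k_*(G)$. Here
$h_*$ is a generalized homology theory, and $\mu_G$ is natural for all
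group homomorphisms. Thus
$$k_*(f)\circ\mu_{G_W}=\mu_\Gamma\circ h_*(f).$$
The map $h_*(f)$ is split injective by Theorem \ref{t:retract}(3). The
map $\mu_\Gamma$ is split injective by Propositions \ref{p:cstar} and
\ref{p:algebraic}. Hence $\mu_{G_W}$ is split injective. The Novikov
conjecture is equivalent to the rational injectivity of \eqref{e:a3};
see \cite{LR}. \qed

\medskip
The rational injectivity of \eqref{e:a1} also has the standard
consequence for scalar curvature \cite{Ros}. We record both statements.

\begin{cor}
Let $G$ be an Artin group, $M$ a closed oriented smooth manifold,
$u\colon M\to BG$ a map, and $x\in H^*(G;\Q)$. Then
$\langle L(M)\cup u^*x,[M]\rangle$ is an oriented homotopy invariant of
$(M,u)$. If $M$ is spin and has a metric of positive scalar curvature,
then $\langle\hat A(M)\cup u^*x,[M]\rangle=0$.
\end{cor}

\section{Related constructions}

\begin{os}
The maps of Lemma \ref{l:stable} are $W$-equivariant, so we may take
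homotopy orbits under any subgroup $W'\le W$. This shows that $Y/W'$ is a
stable retract of $B\pi^{-1}(W')$. Subgroups of exact groups are exact.
Hence \eqref{e:a1} is split injective, and the Novikov conjecture holds,
for every subgroup of $G_W$ which contains the pure Artin group
$P=\pi_1Y$.
\end{os}

\begin{os}
The map $\Phi$ in the proof of Theorem \ref{t:twisted} induces a
homomorphism $G_W\to\Z^{(R)}\rtimes W$ with kernel $[P,P]$. Its image is
the extended Coxeter group of Tits \cite{Ti}, which appears in
\cite[Section 4.2]{CMS} in connection with the Tong--Yang--Ma
representation. That proof shows that the homomorphism is split injective
in rational homology. The target has torsion, however, and so may the
image: in the braid group on three strands, $\sigma_1\sigma_2^{-1}$ has
order three modulo $[P,P]$. This is why the integral statements use the
full groups $\pi_1Y_Q$ and not their abelianizations.
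\end{os}

\begin{os}
The homomorphism $G_W\to\Gamma$ can have a large kernel. For the infinite
dihedral group, $G_W$ is free of rank two while $N$ is abelian. Our
argument gives no control of this kernel. In particular it does not prove
that $G_W$ is exact, nor that the assembly maps are surjective, so it
does not settle the Farrell--Jones or Baum--Connes conjectures for Artin
groups.
\end{os}

\end{document}
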